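\documentclass[11pt,oneside]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[margin=25mm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\h}{\mathfrak h}
\newcommand{\Pcal}{\mathcal P}
\newcommand{\Ical}{\mathcal I}
\newcommand{\Wcal}{\mathcal W}
\newcommand{\Ocal}{\mathcal O}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\setlist{nosep,leftmargin=2em}

\title{\bfseries A Classification of Quantum Integrable\\
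Exponential Interactions in the Heisenberg Vertex Algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We classify the connected systems of exponential fields in a Heisenberg
vertex algebra that admit a local conserved charge of higher spin. The
exponents are complex vectors spanning the space of fields, and their
squared lengths are not nonpositive rational numbers. This includes every
real coupling. A nonconformal system has such a charge if and only if its
exponents are, up to strong--weak duality and scale, the simple roots of an
affine Kac--Moody algebra. Its charges then commute, and we count them at
every such coupling, apart from one family of spins in type $A_{2n}^{(2)}$.
A conformal system can have charges beyond its Virasoro algebra only if it
comes from a finite root system or is one of five isolated
noncrystallographic systems. Three of these, $I_2(5)$, $H_3$ and $H_4$, are
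shown to define $W$-algebras with generators of weights $(2,5)$, $(2,6,10)$
and $(2,12,20,30)$. As an application, the known list of integrable primary
perturbations of the Virasoro algebra is complete for all
$c\notin(-\infty,1]$, and for all but countably many of the remaining $c$.
\end{abstract}
\begingroup\footnotesize\tableofcontents\endgroup

\section{Introduction}\label{sec:intro}
A finite set $B$ of vectors in a Euclidean space defines the field equation
\[
 \varphi_{xt}=\sum_{\beta\in B}\mu_\beta\,\beta\,e^{(\beta,\varphi)}.
\]
Its local conservation laws have densities that are differential
polynomials in $\varphi_x$. For a single field, Zhiber and Shabat \cite{ZS}
showed that the nonlinear equations with higher symmetries are those with
potentials
\[
 e^{\varphi},\qquad e^{\varphi}+e^{-\varphi},\qquad
 e^{\varphi}+e^{-2\varphi},
\]
up to rescaling. For several fields the standard integrable examples are
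the Toda equations, in which $B$ consists of the simple roots of a finite
or affine root system.

In the quantum theory the densities form a Heisenberg vertex algebra $\pi$
with translation operator $T$. Each exponential becomes the highest weight
vector $\ket\beta$ of a Fock module $\pi_\beta$. A class $H\in\pi/T\pi$ of
weight $s+1$ is a \emph{charge of spin $s$} if
\begin{equation}\label{eq:charge}
 H(0)\ket\beta\in T\pi_\beta\qquad\text{for all }\beta\in B.
\end{equation}
This is the condition for conservation to first order in the $\mu_\beta$
\cite{Zam,FF}. The quantum KdV Hamiltonians are the charges of
$B=\{\beta,-\beta\}$. The lengths of the exponents now play the role of
Planck's constant. We ask which sets $B$ have a charge of spin greater than
one, at a given finite coupling.

Call $B$ \emph{conformal} if all its exponentials have weight one for a
common conformal vector, and put $\beta^\vee:=\beta/(\beta,\beta)$. We
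allow complex exponents.
\begin{quote}
\textbf{Main result (Theorem~\ref{thm:main}).}
Let $B$ be a connected spanning set with $(\beta,\beta)\notin\Q_{\le0}$ for
all $\beta\in B$. If $B$ is not conformal, it has a charge of spin greater
than one if and only if, after replacing some $\beta$ by $\beta^\vee$, it
is a multiple of the set of simple roots of an affine Kac--Moody algebra.
If $B$ is conformal and has a charge outside its Virasoro algebra, it comes
in the same way from a finite root system, or it is one of five exceptional
systems, of Coxeter types $I_2(5)$, $I_2(8)$, $I_2(12)$, $H_3$, $H_4$.
\end{quote}
Thus one higher charge of a nonconformal system forces an infinite
commuting hierarchy. The theorem also counts the charges of the affine
systems, and constructs $W$-algebras for $I_2(5)$, $H_3$ and $H_4$. The
exceptional systems occur at isolated irrational couplings, so the
classical limit does not detect them.

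Zamolodchikov \cite{Zam} found the integrable perturbations $\Phi_{1,3}$,
$\Phi_{1,2}$ and $\Phi_{2,1}$ by a counting argument; for $\Phi_{1,5}$ see
\cite{KTW}. Feigin and Frenkel \cite{FF} constructed the charges of all
affine Toda theories and determined them for generic coupling. The duality
$\beta\mapsto\beta^\vee$ is treated in \cite{FF,KW2}. Zhao \cite{Zhao}
recently proved an explicit formula and a uniqueness theorem for the KdV
charges in the Virasoro algebra at every central charge. Our counting
statement is a uniqueness theorem of that kind for all affine types,
although it excludes the couplings in $\Q_{\le0}$, which \cite{Zhao}
covers.

In the converse direction, classical exponential systems were studied in
\cite{ShY}, and their mechanical analogues were classified in
\cite{AvM,KT}. Litvinov and Spodyneiko \cite{LS} studied quantum screening
systems with a current of weight three, and Dorey and Polvara \cite{DP}
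studied the constraints from tree-level scattering. We know of no earlier
quantum classification valid for all spins. Abstract $W$-algebras with
generators of weights $(2,5)$ and $(2,8)$ were found by solving Jacobi
identities \cite{KW1,BFK}. Their irrational central charges,
$134\pm60\sqrt5$ and $350\pm252\sqrt2$, are exactly those of our systems
$I_2(5)$ and $I_2(8)$. The algebras of types $H_3$ and $H_4$ appear to be
new.

Three questions are not settled here. We do not decide whether $I_2(8)$ and
$I_2(12)$ have charges outside the Virasoro algebra. In type $A_{2n}^{(2)}$
we only bound the number of charges whose spin is an odd multiple of
$2n+1$. We also do not treat squared lengths in $\Q_{\le0}$, which include
fermionic screenings and the minimal models. Some such restriction is
needed: if $(\beta,\beta)=-\frac12$, then $\{\beta,-\beta\}$ has a charge
of spin two.

The proof has four steps.
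\begin{enumerate}[label=(\roman*)]
\item The leading symbol of a charge is invariant under the reflections in
the exponents. Unless the symbol depends only on the stress tensor, these
reflections generate a finite group.
\item A leading-order calculation in a Verma module shows that each
exponent is a degenerate weight for the Virasoro algebra of every other
exponent. With duality this gives four integrality conditions for each
pair, which can be solved completely.
\item For an affine system, the subleading symbol forces the leading one to
be conserved by a family of first-order flows. This gives commutativity and
a bound on the number of charges.
\item A gluing lemma for jets of invariants reduces the existence of the
exceptional $W$-algebras to rank two.
\end{enumerate}

Section~\ref{sec:screening} describes a single exponential, and
Section~\ref{sec:reflection} derives the necessary conditions.
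Section~\ref{sec:main} states the main theorem and proves the
classification. Sections~\ref{sec:affine} and~\ref{sec:exceptional} treat
the affine and the exceptional systems, and Section~\ref{sec:vir} gives the
Virasoro application. The appendix computes the charge of type $I_2(5)$.

\section{Screening operators and leading symbols}\label{sec:screening}

\subsection{The Heisenberg algebra and its charges}
Let $\h$ be a complex vector space of dimension $n$ with a nondegenerate
symmetric form. The vertex algebra $\pi$ is generated by the components
$J^x=(x,J)$ of an $\h$-valued field $J$. Our conventions are
\[
 J^x(z)J^y(w)\sim-\frac{(x,y)}{2(z-w)^2},\qquad
 J^x_0\ket\gamma=-(x,\gamma)\ket\gamma,\qquad
 T\ket\gamma=2J^\gamma_{-1}\ket\gamma .
\]
Real coupling corresponds to real exponents and a positive definite form.

Normal ordering identifies $\pi$ with the ring $\Pcal$ of differential
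polynomials in $J$, and $T$ with $\partial$. The \emph{degree} of a
monomial is its number of factors. Its weight is its degree plus its number
of derivatives. A Wick contraction lowers the degree by two, so $\Pcal$ is
also the associated graded ring $\gr\pi$ for the degree filtration. We
write $\int f$ for the class of $f$ in $\Pcal/\partial\Pcal$. A class $K$
of degree $d>0$ is determined by its gradient $E=\delta K/\delta J$, since
$dK=\int(J,E)$.

Let $\Ical(B)$ be the space of classes of positive weight that satisfy
\eqref{eq:charge}. It is graded by weight. It is closed under the bracket
$\{H,H'\}=H(0)H'$, because zero modes commute with $T$. It always contains
the \emph{momentum} $\int(J,J)$. Throughout we assume:
\begin{quote}
(H) The set $B\subset\h$ is finite, spans $\h$, is not a union of two
nonempty orthogonal subsets, and satisfies
$(\beta,\beta)\notin\Q_{\le0}$ for all $\beta\in B$.
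\end{quote}
Let $G$ be the group generated by the reflections $s_\beta$, $\beta\in B$.
A \emph{root} is an element of $GB$. A $G$-invariant subspace either
contains a given $\beta\in B$ or is orthogonal to it, so (H) implies that
$G$ acts irreducibly.

The system $B$ is conformal if some $Q\in\h$ satisfies
$(Q,\beta)=(\beta,\beta)+1$ for all $\beta\in B$. The common conformal
vector is then
\[
 \omega_Q:=-(J,J)+(Q,\partial J),\qquad c=n+6(Q,Q).
\]

\subsection{The kernel of one screening operator}
Write $\beta=be$ with $(e,e)=1$, and set
\[
 X:=(e,J),\qquad q:=b+b^{-1},\qquad \omega_\beta:=-X^2+q\,\partial X .
\]
Thus $\beta+\beta^\vee=qe$, and $\omega_\beta=\omega_{\beta^\vee}$ is a
Virasoro vector of central charge $1+6q^2$. Let $J^\perp$ be the component
of $J$ in $e^\perp$, and let $\pi^\perp$ be the algebra it generates. Let
$\Wcal_\beta$ be generated by $\omega_\beta$ and $\pi^\perp$. The
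derivatives of $u:=-X^2$ and of $J^\perp$ are algebraically independent.
Hence $\Wcal_\beta$ is the tensor product of $\pi^\perp$ with the universal
Virasoro algebra, and $\gr\Wcal_\beta$ is the ring of differential
polynomials in $u$ and $J^\perp$.

For $\gamma=ae+\gamma^\perp$ we have
$\pi_\gamma=F_a\otimes\pi^\perp_{\gamma^\perp}$. Here $F_a$ is the rank-one
Fock module, of highest weight $\Delta(a)=a(q-a)$. Put
$\N:=\{0,1,2,\ldots\}$.

\begin{definition}
The vector $\gamma$ is \emph{dominant for $\beta$} if
$-2a\in\N b+\N b^{-1}$, that is, if
$-2(\beta,\gamma)\in\N(\beta,\beta)+\N$.
\end{definition}

We use three standard facts about the Virasoro algebra \cite{FFu,IK}.
\begin{enumerate}[label=(V\arabic*),leftmargin=3em]
\item The Verma module $M(\Delta(a))$ is reducible exactly when
$\pm(q-2a)=rb+sb^{-1}$ for some integers $r,s\ge1$.
\item The natural map $M(\Delta(a))\to F_a$ is bijective unless
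$-2a\in\N b+\N b^{-1}$.
\item The contragredient of $F_a$ is $F_{q-a}$.
\end{enumerate}
The screening operator $S_\beta:\pi\to\pi_\beta$ is the residue of the
vertex operator of $\ket\beta$. It commutes with $T$ and with the modes of
$\Wcal_\beta$. By skew-symmetry, $H(0)\ket\beta\equiv-S_\beta H$ modulo
$T\pi_\beta$.

\begin{proposition}\label{prop:kernel}
If $(\beta,\beta)\notin\Q_{\le0}$, then $\ker S_\beta=\Wcal_\beta$. A class
$H$ satisfies \eqref{eq:charge} for $\beta$ if and only if it has a
representative in $\Wcal_\beta$. In particular,
$\Ical(B)=\Ical(B\cup B^\vee)$.
\end{proposition}
\begin{proof}
The module $F_b$ has highest weight one. Reducibility of $M(1)$ would
require $rb+sb^{-1}=\pm(b-b^{-1})$, hence $b^2\in\Q_{<0}$. So $F_b=M(1)$ is
irreducible. Since $S_\beta X\ne0$, the map $F_0\to F_b$ is onto. Its
kernel has the character of the universal Virasoro algebra and contains
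that algebra, so the two coincide. Tensoring with $\pi^\perp$ shows that
$S_\beta$ is onto with kernel $\Wcal_\beta$.

If $S_\beta H=T\psi$, write $\psi=S_\beta H'$. Then
$H-TH'\in\Wcal_\beta$. The converse is clear. The last assertion follows
from $\Wcal_\beta=\Wcal_{\beta^\vee}$.
\end{proof}
We call $B$ and $B'$ \emph{equivalent} if $B\cup B^\vee=B'\cup B'^\vee$.

\subsection{The two leading symbols}
Let $H$ be a nonzero charge of fixed weight. Write
$H=H_d+H_{d-1}+\cdots$ by degree, with $H_d\ne0$. From now on $E$ denotes
the gradient of $H_d$.

\begin{lemma}\label{lem:symbols}
The class $H_d$ is $G$-invariant, and $(\alpha,J)$ divides $(\alpha,E)$ for
every root $\alpha$. For $\beta\in B$,
\begin{equation}\label{eq:subleading}
 \boxed{(1-s_\beta)H_{d-1}=-C(\beta+\beta^\vee),\qquad
 C(\alpha):=\int(\alpha,E)\,\frac{(\alpha,\partial J)}{(\alpha,J)}.}
\end{equation}
\end{lemma}
\begin{proof}
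Choose a representative of $H$ in $\Wcal_\beta$ of least degree, and let
$\Psi(u,J^\perp)$ be its symbol. By minimality, $\Psi$ is not the
derivative of a differential polynomial in $u$ and $J^\perp$. Put
$A:=\delta\Psi/\delta u$. The gradient of $\Psi$ with respect to $J$ has
components $-2XA$ and $\delta\Psi/\delta J^\perp$, which do not both
vanish. Hence $H_d=\int\Psi$ and
\begin{equation}\label{eq:A}
 (e,E)=-2A\,(e,J).
\end{equation}
This proves invariance under $s_\beta$ and divisibility for $\beta$.
Invariance under $G$ extends divisibility to all roots.

Contractions do not contribute in degree $d-1$. Therefore $H_{d-1}$ is the
sum of a functional of $u,J^\perp$ and of $q\int A\,\partial X$. The first
summand is even under $s_\beta$ and the second is odd. With \eqref{eq:A}
this gives \eqref{eq:subleading}.
\end{proof}
Note that $C(\lambda\alpha)=\lambda C(\alpha)$ for scalars $\lambda$, and
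$gC(\alpha)=C(g\alpha)$ for $g\in G$. There is no charge of weight one,
because $G$ fixes no nonzero vector.

\section{Reflection groups and dominance}\label{sec:reflection}

\subsection{Essential charges and finiteness}
\begin{definition}
A nonzero homogeneous charge is \emph{essential} if $n=1$ and its weight is
at least three, or if $n\ge2$ and $E$ is not of the form $rJ$ with
$r\in\Pcal$.
\end{definition}
For $r$ in the fraction field of $\Pcal$, set
$U_r:=\{x\in\h:(x,E)=r\,(x,J)\}$.

\begin{lemma}\label{lem:radial}
If $\dim U_r\ge2$, or if $r$ is constant and $U_r\ne0$, then $E=rJ$ and $H$
is not essential.
\end{lemma}
\begin{proof}
The group $G$ permutes the subspaces $U_r$, and two distinct ones meet in
zero. If $\dim U_r\ge2$, then $s_\beta U_r$ meets $U_r$ in the nonzero
space $U_r\cap\beta^\perp$, so $s_\beta U_r=U_r$. Irreducibility gives
$U_r=\h$. Then $r$ is a polynomial, because $r\,(x,J)$ is a polynomial for
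two independent vectors $x$. If $r$ is constant, $U_r$ is again invariant.
In that case $E=rJ$, and $H$ has weight two.
\end{proof}

\begin{proposition}\label{prop:finite}
If $B$ has an essential charge, then $G$ is finite.
\end{proposition}
\begin{proof}
Suppose that the plane spanned by $x,y$ contains infinitely many pairwise
nonproportional roots $\alpha$. By Lemma~\ref{lem:symbols}, the polynomial
$(x,E)(y,J)-(y,E)(x,J)$ is divisible by every such $(\alpha,J)$, so it
vanishes. This contradicts Lemma~\ref{lem:radial}.

Each plane therefore contains finitely many root lines. Normalize the roots
to unit length. The inner product of any two of them is then the cosine of
a rational multiple of $\pi$. These inner products lie in a finitely
generated field, which contains only finitely many such cosines. A root is
determined by its inner products with $B$, so there are finitely many
roots. They span $\h$ and are permuted by $G$.
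\end{proof}

\subsection{The calculation in a Verma module}
\begin{proposition}\label{prop:dominance}
Suppose that $B$ has an essential charge. If $\beta,\gamma\in B\cup B^\vee$
and $\gamma\notin\{\beta,\beta^\vee\}$, then $\gamma$ is dominant for
$\beta$.
\end{proposition}
\begin{proof}
Suppose not. By (V2), $\pi_\gamma=M(\Delta)\otimes\pi^\perp_{\gamma^\perp}$
with $\Delta=\Delta(a)$. Represent $H$ in $\Wcal_\beta$ as in
Lemma~\ref{lem:symbols}. By Proposition~\ref{prop:kernel},
$H(0)\ket\gamma\in T\pi_\gamma$.

Call $L_{-m}$ with $m\ge2$, and $J^\perp_{-m}$ with $m\ge1$, the
\emph{creation modes}. Give them degrees two and one, and identify their
symbols with the Taylor coefficients of $u$ and $J^\perp$. The zero mode of
a normally ordered monomial is a sum of products with creation modes on the
left and at least one other mode on the right. A product of $k$ modes $L_m$
with $m\ge-1$ sends $\ket\gamma$ to a multiple of $L_{-1}^j\ket\gamma$,
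where $j\le k$.

The terms with exactly one noncreation mode give the residue at $z=0$ of
the first variation of the density under
$\delta u=L_{-1}z^{-1}+\Delta z^{-2}$ and
$\delta J^\perp=-\gamma^\perp z^{-1}$. For the symbol $\Psi$ this residue is
\begin{equation}\label{eq:single}
 A\,L_{-1}+\Delta\,\partial A-(\gamma^\perp,E).
\end{equation}

\textbf{Step 1. The case $\gamma^\perp\ne0$.}
Give $L_{-1}$ degree one. The associated graded space of $\pi_\gamma$ is a
polynomial ring, on which $T$ acts as multiplication by
$L_{-1}+2(\gamma^\perp,J)$. Terms with $k$ noncreation modes have degree at
most $d-k$. By \eqref{eq:single}, the part of $H(0)\ket\gamma$ of degree
$d-1$ is $AL_{-1}-(\gamma^\perp,E)$. It must be divisible by the symbol of
$T$, so
\[
 (\gamma^\perp,E)=-2A\,(\gamma^\perp,J).
\]
With \eqref{eq:A}, this shows that $U_{-2A}$ contains $e$ and
$\gamma^\perp$, contrary to Lemma~\ref{lem:radial}.

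\textbf{Step 2. The case $\gamma^\perp=0$.}
The vectors $Z\ket\gamma$, with $Z$ an ordered monomial in the creation
modes, give a basis of $\pi_\gamma/T\pi_\gamma$. In this quotient
$ZL_{-1}^j\ket\gamma=((-\partial)^jZ)\ket\gamma$. Terms containing
$J^\perp_m$ with $m\ge0$ vanish. Terms with $k$ noncreation Virasoro modes
have degree at most $d-2k$. Thus the part of degree $d-2$ is
\begin{equation}\label{eq:parallel}
 (\Delta-1)\,\partial A=0 .
\end{equation}
We have $\Delta\ne1$, since $a\ne b^{\pm1}$. So $A$ is constant, and
\eqref{eq:A} again contradicts Lemma~\ref{lem:radial}.
\end{proof}

\subsection{Charges that are not essential}
\begin{proposition}\label{prop:virasoro}
Suppose that $B$ has no essential charge. If $B$ is not conformal, then
$\Ical(B)$ is spanned by the momentum. If $B$ is conformal, every charge is
represented in the Virasoro algebra generated by $\omega_Q$.
\end{proposition}
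\begin{proof}
A charge of weight two is a multiple of the momentum, by irreducibility of
$G$. So let $H$ have weight at least three. Then $n\ge2$ and $E=rJ$, with
$r$ a nonconstant polynomial.

\textbf{Step 1. The leading symbol.}
Consider the local rotations $\delta J=fRJ$, where
$R\in\mathfrak{so}(\h)$ and $f$ is an arbitrary function. They preserve
$H_d$, because $(E,RJ)=0$. Hence $E$ transforms like $J$, and $r$ is
invariant. Any jet with $(J,J)\ne0$ can be rotated to a jet with values in
$\C e$. Thus $r$ is determined by its restriction to such jets.

Put $P(u):=\Psi(u,0)$. The gradient of $\int P(-(J,J))$ is also an
invariant multiple of $J$, and it agrees with $E$ on these jets. Therefore
\begin{equation}\label{eq:radialsymbol}
 H_d=\int P\bigl(-(J,J)\bigr).
\end{equation}

\textbf{Step 2. The background charge.}
The linear map $\theta(x):=\int r\,(x,\partial J)$ is
$O(\h)$-equivariant. If $\theta(x)=0$, a local rotation gives
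$\partial r\cdot(x,RJ)=0$ for all $R$, so $x=0$. Hence $\theta$ is
injective. The classes of a fixed weight form a finite-dimensional
representation of the reductive group $O(\h)$, so they project
equivariantly onto $\theta(\h)$.

Write the projection of $H_{d-1}$ as $-\frac12\theta(Q)$. Since
$C=\theta$ on the root lines, \eqref{eq:subleading} gives
$(1-s_\beta)Q=2(\beta+\beta^\vee)$. This says
$(Q,\beta)=(\beta,\beta)+1$, so $B$ is conformal.

\textbf{Step 3. Induction.}
The vector $\omega_Q$ lies in every $\Wcal_\beta$. By
\eqref{eq:radialsymbol}, a normally ordered differential polynomial in
$\omega_Q$ defines a charge with leading symbol $H_d$. Subtracting it
lowers the degree of $H$, and we repeat the argument.
\end{proof}

\section{Admissible systems and the main theorem}\label{sec:main}

\subsection{The list of systems}
Let $\alpha_i$ be the simple roots of an indecomposable Cartan matrix of
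finite or affine type. In the affine case, take them modulo the null root.
Normalize the form to be rational and positive definite on their real span.
We say that $B$ is of \emph{finite} or \emph{affine type} if it is
equivalent to $\{b\alpha_i\}$ for some $b$. Condition (H) then means
$b^2\notin\Q_{\le0}$.

Put $\tau:=(1+\sqrt5)/2$. An \emph{exceptional system} is equivalent to a
set of simple roots of one of the following Coxeter groups, with the
indicated squared lengths, or to a set whose Gram matrix is a Galois
conjugate of one of these.
\begin{center}
\begin{tabular}{lll}
\toprule
Type & Squared lengths & Central charge\\
\midrule
$I_2(5)$ & $\tau,\ \tau$ & $134+60\sqrt5$\\
$I_2(8)$ & $1+\sqrt2,\ \sqrt2$ & $350+252\sqrt2$\\
$I_2(12)$ & $1+\sqrt3,\ (1+\sqrt3)/2$ & $806+468\sqrt3$\\
$H_3$ & all $\tau$ & $735+330\sqrt5$\\
$H_4$ & all $\tau$ & $8308+3720\sqrt5$\\
\bottomrule
\end{tabular}
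\end{center}
Finite and exceptional systems are conformal, since they are equivalent to
bases of $\h$. Affine systems are not. Indeed, a relation
$\sum a_i\alpha_i=0$ with positive integers $a_i$ would give
$\sum a_i(b^2(\alpha_i,\alpha_i)+1)=0$, so that $b^2\in\Q_{<0}$.

\begin{theorem}[Main theorem]\label{thm:main}
Let $B$ satisfy \textup{(H)}.
\begin{enumerate}[label=(\roman*)]
\item \emph{Classification.} Suppose that $B$ is not finite, affine or
exceptional in the above sense. If $B$ is not conformal, the momentum spans
$\Ical(B)$. If $B$ is conformal, every charge is represented in the
Virasoro algebra of $\omega_Q$.
\item \emph{Affine systems.} If $B$ is of affine type, its charges commute.
The dimension of the space of charges of spin $s$ is the multiplicity of
$s$ among the exponents of the affine algebra. The only possible exception
is type $A_{2n}^{(2)}$ with $s$ an odd multiple of $2n+1$, where the
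dimension is at most one.
\item \emph{Exceptional $W$-algebras.} If $B$ is exceptional of type
$I_2(5)$, $H_3$ or $H_4$, then $\bigcap_{\beta\in B}\ker S_\beta$ is freely
generated by fields of weights $(2,5)$, $(2,6,10)$ or $(2,12,20,30)$,
respectively.
\end{enumerate}
In particular, a nonconformal system has a charge of spin greater than one
if and only if it is of affine type.
\end{theorem}
The exception in (ii) does occur. For $(\beta,\beta)=2$, the system
$\{\beta,-\beta/2\}$ of type $A_2^{(2)}$ is equivalent to
$\{\beta,-\beta\}$, which has charges of every odd spin.

By Proposition~\ref{prop:virasoro}, part (i) amounts to showing that a
system with an essential charge is on the list. We assume for the rest of
this section that $B$ has an essential charge.

\subsection{Pairs of exponents}
Let $\beta,\gamma\in B\cup B^\vee$ be nonorthogonal, with
$\gamma\notin\{\beta,\beta^\vee\}$. Put
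\[
 x:=(\beta,\beta),\qquad y:=(\gamma,\gamma),\qquad
 p:=-2(\beta,\gamma),\qquad t:=p^2/(xy).
\]
Proposition~\ref{prop:dominance}, applied in both directions and to the
duals, gives
\begin{equation}\label{eq:four}
 \boxed{p,\ p/y\in\N x+\N,\qquad p,\ p/x\in\N y+\N.}
\end{equation}
By Proposition~\ref{prop:finite}, $t$ is four times the squared cosine of a
rational multiple of $\pi$. So all its Galois conjugates lie in $(0,4]$.

Call the pair \emph{standard} if $p/x$ and $p/y$ are positive integers. If
$(\beta,\gamma)$ is standard, so is $(\beta^\vee,\gamma^\vee)$.

\begin{lemma}\label{lem:pairs}
Either $(\beta,\gamma)$ or $(\beta,\gamma^\vee)$ is standard, or
$\{\beta,\gamma\}$ is exceptional of type $I_2(5)$, $I_2(8)$ or $I_2(12)$.
\end{lemma}
\begin{proof}
\textbf{Step 1. Positive squared lengths.}
Assume $x,y>0$. Passing to duals, we may take $x,y\ge1$. Write
$p=y(mx+l)=x(m'y+l')$ with $m,l,m',l'\in\N$. If $m=m'=0$, the pair is
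standard. By symmetry, let $m\ge1$. If $m\ge2$ or $l\ge1$, then
\[
 p\ge y(x+1)\ge2\sqrt{xy}\ge p .
\]
So $x=y=1$ and $p=2$, and the pair is standard. There remains the case
$p=xy=t$.

If $t$ is an integer, $(\beta,\gamma^\vee)$ is standard. Otherwise $t<4$,
and \eqref{eq:four} gives $t=m_1x+l_1=m_2y+l_2$ with $m_1,m_2\ge1$. If
$l_1=0$, then $y=m_1$, which would make $t$ an integer. Hence $l_1\ge1$,
and likewise $l_2\ge1$. Each $(m_i,l_i)$ is therefore $(1,1)$, $(1,2)$ or
$(2,1)$. Moreover, $t$ is the larger root of
\[
 (t-l_1)(t-l_2)=m_1m_2\,t .
\]
This root is less than four only if $(4-l_1)(4-l_2)>4m_1m_2$. That
inequality forces one of the two pairs to be $(1,1)$. The three choices for
the other pair give
\[
 t=\tau^2=4\cos^2\frac\pi5,\qquad t=2+\sqrt2=4\cos^2\frac\pi8,\qquad
 t=2+\sqrt3=4\cos^2\frac\pi{12}.
\]
The values $x=(t-l_1)/m_1$ and $y=(t-l_2)/m_2$ are those in the table.

\textbf{Step 2. Complex squared lengths.}
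Put $v:=(x,1)^{\mathsf T}$ and $w:=(y,1)^{\mathsf T}$. By \eqref{eq:four}
there are $2\times2$ matrices $M,M'$ over $\N$ with $Mv=(p/y)w$ and
$M'w=(p/x)v$. Hence $M'Mv=tv$.

Suppose $t$ is rational. If $x,y$ are both rational, they are positive by
(H), and Step~1 applies. If, say, $x$ is irrational, then $M'M=t\cdot1$. A
nonnegative matrix with a nonnegative inverse is monomial. If $M$ is
diagonal, $(\beta,\gamma)$ is standard. If it is antidiagonal,
$(\beta,\gamma^\vee)$ is standard.

Suppose $t$ is irrational. Then the off-diagonal entries of $M'M$ are
positive, and its eigenvalues are $t$ and its conjugate. Apply an
automorphism of $\C$ that makes $t$ the larger eigenvalue. Its eigenvector
is positive, so $x>0$. Now \eqref{eq:four} gives $p>0$ and $y>0$, and
Step~1 applies.
\end{proof}

\subsection{Proof of the classification}
Form the connected graph whose vertices are the sets
$\{\beta,\beta^\vee\}$, $\beta\in B$, and whose edges are the nonorthogonal
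pairs. By Lemma~\ref{lem:pairs}, each edge is either exceptional, or
standard for suitable representatives.

\textbf{Step 1. Systems with positive squared lengths.}
Here the Gram matrix is real by \eqref{eq:four}. The finite group $G$ acts
absolutely irreducibly on the real span of $B$, so its invariant form is
definite, and hence positive. The angle between two vertices is
$\pi-\pi/m$, where
\[
 m\in\{2,3,4,5,6,8,12,\infty\}.
\]
Our graph is therefore a connected Coxeter graph with positive semidefinite
form. By the classification of these graphs \cite[Section~2.7]{Hum}, it is
finite or affine. In particular, it is a tree or a cycle with all labels
three.

The labels $5,8,12$ occur only in $I_2(5)$, $I_2(8)$, $I_2(12)$, $H_3$ and
$H_4$. A standard edge with label three joins vectors of equal length. So
if one of these labels occurs, $B$ is exceptional. If none occurs, we can
choose representatives making every edge standard. On a tree, do this
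successively. On a cycle, choose all lengths equal.

\textbf{Step 2. Reduction to positive lengths.}
Along an edge, the squared lengths are either positive rational multiples
of each other, up to inversion, or real numbers of the same sign. If there
is an exceptional edge, apply an automorphism of $\C$ that makes its squared
lengths positive. All squared lengths are then positive, and Step~1 shows
that $B$ is exceptional.

Otherwise, choose representatives making the edges of a spanning tree
standard. All their squared lengths are positive rational multiples of one
number $x_0$. If another edge $(\beta,\gamma)$ is not standard, then
$(\beta,\gamma^\vee)$ is, and so $x_0^2\in\Q_{>0}$. By (H), some Galois
conjugate of $x_0$ is positive. Step~1 then supplies a different choice in
which every edge is standard.

\textbf{Step 3. The Cartan matrix.}
Let $\beta_i$ be representatives with all edges standard. The numbers
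$2(\beta_i,\beta_j)/(\beta_i,\beta_i)$ form an indecomposable symmetrizable
generalized Cartan matrix. Up to a scalar the Gram matrix is rational, with
positive diagonal. As in Step~1, finiteness of $G$ makes it positive
semidefinite. The Cartan matrix is therefore of finite or affine type
\cite[Chapter~4]{Kac}. This proves Theorem~\ref{thm:main}(i).\qed

\section{The charges of an affine system}\label{sec:affine}
Let $B=\{b\alpha_0,\ldots,b\alpha_n\}$ be of affine type. Then $G$ is a
finite Weyl group. Let $R_+$ contain one rational vector normal to each of
its mirrors, with $G$-invariant lengths. We keep the notation $H,H_d,E$.

\subsection{Flows that preserve the leading symbol}
\begin{lemma}\label{lem:flows}
There are $G$-invariant numbers $k_\alpha\in\Q_{>0}\,b+\Q_{>0}\,b^{-1}$,
independent of $H$, with the following property. Define
\[
 x*y:=\sum_{\alpha\in R_+}k_\alpha
      \frac{(\alpha,x)(\alpha,y)}{(\alpha,J)}\,\alpha .
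\]
Then $J*y=\kappa y$ for a constant $\kappa\ne0$, and
\begin{equation}\label{eq:flows}
 \boxed{\int(E,\,x*\partial J)=0\qquad(x\in\h).}
\end{equation}
\end{lemma}
\begin{proof}
Let the affine Weyl group act on the real span of the $\alpha_i$, with the
$\alpha_i$ as inward normals of an alcove with rational vertices. Write a
translation by $x$ as a reduced word in the simple reflections. The linear
parts satisfy $s_{i_1}\cdots s_{i_l}=1$. Hence
\[
 0=\sum_{j=1}^l s_{i_1}\cdots s_{i_{j-1}}(1-s_{i_j})H_{d-1}
  =-\sum_{j=1}^lC\Bigl(b\rho_j+\frac{\rho_j}{b\,(\rho_j,\rho_j)}\Bigr),
 \qquad\rho_j:=s_{i_1}\cdots s_{i_{j-1}}\alpha_{i_j},
\]
by \eqref{eq:subleading}. The $\rho_j$ are the normals of the walls that
separate the alcove from its translate, and $(\rho_j,x)<0$.

The walls perpendicular to a given $\alpha$, together with the lengths of
their normals, repeat periodically. So the arguments of $C$ that are
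parallel to $\alpha$ add up to $-k_\alpha(\alpha,x)\alpha$, with $k_\alpha$
as stated. We obtain $\sum k_\alpha(\alpha,x)C(\alpha)=0$. This is
\eqref{eq:flows} for $x$ in a lattice, and hence for all $x$.

The map $y\mapsto J*y$ commutes with $G$, so it is a scalar $\kappa$. Its
trace $\sum k_\alpha(\alpha,\alpha)$ is nonzero because
$b^2\notin\Q_{\le0}$.
\end{proof}

The next argument uses a triangular derivation. For one field it reduces to
the diagonal and splitting operators of \cite[Section~4.2]{Zhao}. We write
$J^{(k)}:=\partial^kJ$ and $J':=\partial J$.

\begin{proposition}\label{prop:noderivatives}
We have $H_d=\int F(J)$ for a $G$-invariant polynomial $F$ on $\h$. In
particular, $d$ is the weight of $H$.
\end{proposition}
\begin{proof}
\textbf{Step 1. A derivation that annihilates the gradient.}
Invert the $(\alpha,J)$. Let $D_x$ be the derivation commuting with
$\partial$ such that $D_xJ=x*J'$. The linearization of this flow is
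$\partial\circ(x\,*)$, and $x\,*$ is symmetric. The gradient of
\eqref{eq:flows} is therefore
\[
 D_xE=x*\partial E .
\]
This identity is linear in $x$, so we may substitute $x=J$ after
differentiating. With $Y:=\kappa\partial-D_x|_{x=J}$, we obtain $YE=0$.
Applying the Leibniz rule to $\kappa J'=J*J'$ gives
\[
 YJ=0,\qquad YJ'=J'*J',\qquad
 YJ^{(k)}=(k+1)\,J'*J^{(k)}+\cdots\quad(k\ge2),
\]
where the omitted terms involve only $J^{(l)}$ with $l<k$.

\textbf{Step 2. First integrals.}
Fix a value of $J$ off the mirrors. Suppose that $f$ is a nonzero
polynomial in $J',J'',\ldots$ without constant term, and that $Yf=0$. Order
monomials lexicographically by their degrees in $\ldots,J''',J''$, starting
from the highest derivative. The leading part of $f$ is annihilated by the
derivation obtained from $Y$ by dropping the omitted terms.

Write $J'=\lambda J+\eta$, with $\eta$ in a complement of $\C J$, and take
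the terms of lowest order in $\eta$. Since $J*y=\kappa y$, they are
annihilated by
\[
 \kappa\lambda\Bigl(\lambda\,\partial_\lambda+2\,\eta\cdot\partial_\eta
   +\sum_{k\ge2}(k+1)\,J^{(k)}\cdot\partial_{J^{(k)}}\Bigr).
\]
The operator in parentheses has a positive eigenvalue on every nonconstant
monomial. This is a contradiction.

All monomials of $E$ contain the same number of derivatives. That number
must therefore be zero. Take $F=(J,E)/d$.
\end{proof}

\subsection{Commutativity and the number of charges}
Let $H,H'$ be charges of weights $w,w'$. Their bracket has weight $w+w'-1$.
Its degree is at most $w+w'-2$, since each of its terms involves a
contraction. Proposition~\ref{prop:noderivatives} forces it to vanish. Thus
the charges commute.

The same proposition shows that $H\mapsto F$ is injective on the charges of
spin $s$, and that $\deg F=s+1$. Equation~\eqref{eq:flows} says that the
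one-form $(\nabla F,x*dJ)$ is closed. The derivative of $x*z$ in the
direction $y$ is symmetric in $y$ and $z$. So closedness means that the
Hessian of $F$ commutes with $x\,*$. Apply this identity to the vector $J$
and use Euler's formula. We get
\begin{equation}\label{eq:periods}
 \boxed{\kappa\,\partial_x\nabla F=s\;x*\nabla F\qquad(x\in\h).}
\end{equation}
When all $k_\alpha$ are equal, this is Dubrovin's equation for twisted
periods \cite{Dub}, whose polynomial solutions were determined in
\cite{FS}. We only need an upper bound.

The system \eqref{eq:periods} is regular off the mirrors. Hence $F$ is
determined by the value of $\nabla F$ at one regular point. Let $\sigma$ be
a Coxeter element of $G$, of order $h$, and put $\zeta:=e^{2\pi i/h}$. The
eigenvalues of $\sigma$ are the $\zeta^{m}$, where $m$ runs over the
exponents of $G$. Moreover, $\sigma$ has a regular eigenvector $J_0$ with
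eigenvalue $\zeta$ \cite[Sections~3.16--3.19]{Hum}. Then
\[
 \sigma\nabla F(J_0)=\nabla F(\zeta J_0)=\zeta^s\,\nabla F(J_0).
\]
The dimension in spin $s$ is therefore at most the number of exponents of
$G$ congruent to $s$ modulo $h$.

For the lower bound we use the theorem of Feigin and Frenkel
\cite[Section~4.7]{FF}. It states that for every affine algebra and generic
$b$, the charges have a basis whose spins are the exponents of that
algebra, counted with multiplicity. For $b\ne0$, the operator $T$ is
injective on each $\pi_{b\alpha_i}$. So in each weight $\Ical(B)$ is the
kernel of a map of vector bundles over $\C^\times$, and its dimension is
never smaller than the generic one.

It remains to compare the two bounds, using the table of exponents in
\cite[Chapter~14]{Kac}. For untwisted algebras they agree by that table.
For $A_{2n-1}^{(2)}$ and $D_{n+1}^{(2)}$, both give one charge in every odd
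spin. For $E_6^{(2)}$ and $D_4^{(3)}$, both give one charge in every spin
prime to six. For $A_{2n}^{(2)}$, the upper bound allows one charge in
every odd spin, while the exponents omit the multiples of $2n+1$. This
proves Theorem~\ref{thm:main}(ii).\qed

\section{The exceptional \texorpdfstring{$W$}{W}-algebras}
\label{sec:exceptional}

\subsection{A gluing lemma for jets of invariants}
Let $G$ be a finite Coxeter group acting on $\h$, with simple reflections
$s_i$, $i\in S$, and unit simple roots $e_i$. For $I\subset S$, let $G_I$
be the parabolic subgroup. Regard $\Ocal_I:=\C[\h]^{G_I}$ as a ring of
polynomials in $J$, and let $\Pcal_I\subset\Pcal$ be the differential
algebra it generates. Define $\Pcal_r$ in the same way for any reflection
$r$. Put $\Ocal:=\Ocal_S$. By Chevalley's theorem, $\Pcal_I$ is the ring of
differential polynomials in the basic invariants of $G_I$. It is free over
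$\Ocal$.

\begin{lemma}\label{lem:gluing}
\textup{(a)} We have $\bigcap_i\Pcal_i=\Pcal_S$.

\textup{(b)} Let $f_i\in\Pcal$ for $i\in S$. Suppose that for each pair
$i,j$ there is $f_{ij}\in\Pcal$ with $f_{ij}-f_i\in\Pcal_i$ and
$f_{ij}-f_j\in\Pcal_j$. Then there is $f\in\Pcal$ with $f-f_i\in\Pcal_i$
for all $i$.
\end{lemma}
\begin{proof}
Fix the number of derivatives. All modules are then finitely generated over
$\Ocal$, and each $\Pcal/\Pcal_I$ has projective dimension at most one. By
the Auslander--Buchsbaum formula, a module of projective dimension at most
$k$ has no nonzero element supported in codimension greater than $k$. We
also use that the stabilizer of a point is conjugate to some $G_I$, and
that the points with $|I|>k$ have codimension greater than $k$.

\textbf{Step 1. Averaging near a point.}
Let $x\in\h$ have stabilizer $G_I$. Let $\delta_I$ be the product of the
$(\alpha,J)^2$ over the positive roots outside $G_I$. The map
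$\h/G_I\to\h/G$ is \'etale where $\delta_I\ne0$. Hence
$\delta_I^N\Pcal_I\subset\Ocal_I\Pcal_S$ for large $N$. Similarly, an
$r$-invariant element divisible by $(\alpha_r,J)^{2N}$ lies in $\Pcal_r$.

Choose $\phi\in\delta_I^N\Ocal_I$ that is nonzero at $x$ and zero at the
other points of $Gx$. Put $\Tr:=\sum_{w\in G/G_I}w$ and $\Phi:=\Tr\phi$.
Then $\Phi\in\Ocal$ and $\Phi(x)\ne0$.

\textbf{Step 2. Proof of \textup{(a)}.}
An element $f\in\bigcap_i\Pcal_i$ is $G$-invariant. If $|I|\le1$, then
$f\in\Pcal_I$, so $\Phi f=\Tr(\phi f)\in\Pcal_S$. The class of $f$ in
$\Pcal/\Pcal_S$ is thus supported in codimension at least two, and it
vanishes.

\textbf{Step 3. Extending the data to all reflections.}
In (b), we have $(1-s_i)f_i=(1-s_i)f_{ij}$. The assignment
$s_i\mapsto(1-s_i)f_i$ therefore respects the Coxeter relations and defines
a cocycle on $G$. Since $G$ is finite, it is a coboundary. After
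subtracting one element from all the data, $f_i$ is $s_i$-invariant and
$f_{ij}$ is $G_{ij}$-invariant.

We claim that $we_i=e_j$ implies $wf_i-f_j\in\Pcal_j$. We argue by
induction on the length of $w$, as in \cite{Deo}. If $w\ne1$, choose $k$
with $we_k<0$. Write $w=w'v$, where $v\in G_{ik}$ and $w'$ is shortest in
its coset. Then $w'e_i$ and $w'e_k$ are positive, and $w'$ is shorter than
$w$. Since $w'(ve_i)$ is simple, $ve_i=e_l$ with $l\in\{i,k\}$. Modulo
$\Pcal_l$ we have $vf_i\equiv vf_{ik}=f_{ik}\equiv f_l$. The claim for $w'$
now gives the claim for $w$.

Consequently, for each reflection $r=ws_iw^{-1}$, the $r$-invariant element
$g_r:=wf_i$ is well defined modulo $\Pcal_r$.

\textbf{Step 4. Proof of \textup{(b)}.}
Let $|I|\le2$, and let $f_I$ be $0$, $f_i$ or $f_{ij}$ accordingly. It is
$G_I$-invariant, and congruent to $g_r$ modulo $\Pcal_r$ for every
reflection $r\in G_I$. For an arbitrary reflection $r$, consider
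\[
 \Tr(\phi f_I)-\Phi g_r=\sum_{w\in G/G_I}(w\phi)(wf_I-g_r).
\]
The terms with $r\in wG_Iw^{-1}$ lie in $\Pcal_r$. The sum of the others is
$r$-invariant and divisible by $(\alpha_r,J)^{2N}$, so it lies in $\Pcal_r$
too. Thus $\Phi$ annihilates the class of $(f_i)$ in the cokernel of
\[
 \Pcal/\Pcal_S\longrightarrow\bigoplus_i\Pcal/\Pcal_i .
\]
This map is injective by (a), so its cokernel has projective dimension at
most two. The class is supported in codimension at least three, and
therefore vanishes.
\end{proof}

\subsection{Construction of the generators}
Let $B=\{\beta_i\}$ be of type $I_2(5)$, $H_3$ or $H_4$. By Galois
conjugation, we may assume that all squared lengths are $\tau$. Put
$\Wcal_i:=\ker S_{\beta_i}$ and $\Wcal_{ij}:=\Wcal_i\cap\Wcal_j$.
Proposition~\ref{prop:kernel} gives $\gr\Wcal_i=\Pcal_i$.

\textbf{Step 1. Rank two.}
We show that $\gr\Wcal_{ij}=\Pcal_{ij}$. One inclusion is
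Lemma~\ref{lem:gluing}(a) for $G_{ij}$. For the other, it suffices to lift
the basic invariants in the plane of $\beta_i,\beta_j$.

For the label two, use $\omega_{\beta_i}$ and $\omega_{\beta_j}$.
Otherwise, the quadratic invariant lifts to the common conformal vector of
the plane. For the label three, the cubic invariant lifts to the
weight-three field of the $W_3$ algebra \cite{FZ}.

For the label five, Appendix~\ref{app:five} gives a charge $H$ whose symbol
is the quintic invariant. Let $L_1$ be the mode of the common conformal
vector. The eigenvalues of $L_1T$ in weight four have the form $k(2m+k-1)$
with $m+k=5$, $m\ge0$ and $k\ge1$. They are nonzero. The operator
$1-T(L_1T)^{-1}L_1$ on the weight-five space annihilates total derivatives
and preserves $\Wcal_i$ and $\Wcal_j$. So it sends $H$ to an element of
$\Wcal_{ij}$ with the same symbol.

\textbf{Step 2. Arbitrary rank.}
Let $F\in\Pcal_S$ be homogeneous of degree $d$, and write $\pi^{\le k}$ for
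the degree filtration. We show by descending induction on $k<d$ that $F$
has a lift $H$ lying in $\Wcal_i+\pi^{\le k}$ for all $i$. For $k=d-1$, any
lift will do.

Suppose $H$ is given for some $k$. If an element of
$(\Wcal_i+\pi^{\le k})\cap(\Wcal_j+\pi^{\le k})$ has degree greater than
$k$, its symbol lies in $\Pcal_i\cap\Pcal_j=\gr\Wcal_{ij}$. Successive
subtractions therefore give $H\in\Wcal_{ij}+\pi^{\le k}$.

Let $f_i$ and $f_{ij}$ be the parts of degree $k$ of the remainders of $H$
modulo $\Wcal_i$ and $\Wcal_{ij}$. They satisfy the hypothesis of
Lemma~\ref{lem:gluing}(b). Subtracting the resulting $f$ from $H$ lowers
$k$ by one. At $k=-1$ we have $H\in\bigcap_i\Wcal_i$.

Together with Lemma~\ref{lem:gluing}(a), this gives
\[
 \boxed{\gr\bigcap_i\Wcal_i=\Pcal_S .}
\]
The intersection is thus freely generated by lifts of the basic invariants
of $G$. Their degrees are $(2,5)$, $(2,6,10)$ or $(2,12,20,30)$. This
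completes the proof of Theorem~\ref{thm:main}.\qed

\section{Primary perturbations of the Virasoro algebra}\label{sec:vir}
Let $V^c$ be the universal Virasoro vertex algebra with
$c=1+6(b+b^{-1})^2$. Let $L(c,\Delta)$ be its irreducible module with
highest weight vector $v$. Put
$\Delta_{r,s}:=\Delta\bigl(-\tfrac12((r-1)b+(s-1)b^{-1})\bigr)$.

\begin{corollary}\label{cor:vir}
Assume that $c\notin(-\infty,1]$, or that $b^2$ is not algebraic of degree
at most two. Suppose that some $H\in V^c\setminus TV^c$ of weight at least
three satisfies $H(0)v\in L_{-1}L(c,\Delta)$. Then
\[
 \boxed{\Delta\in\{0,\ 1,\ \Delta_{1,2},\ \Delta_{2,1},\ \Delta_{1,3},\
 \Delta_{3,1},\ \Delta_{1,5},\ \Delta_{5,1}\}.}
\]
\end{corollary}
\begin{proof}
In both cases $b^2\notin\Q_{\le0}$. Write $\Delta=\Delta(a)=\Delta(q-a)$.
The numbers $a$ and $q-a$ cannot both be dominant for $b$, so we may assume
that $q-a$ is not. By (V2) and (V3), $F_a$ is the contragredient of a Verma
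module. Hence it contains $L(c,\Delta)$, and $H(0)\ket a\in TF_a$. The class
of $H$ in $\pi/T\pi$ is nonzero, by the proof of Lemma~\ref{lem:symbols}.

If $a$ is not dominant, \eqref{eq:parallel} gives $\Delta=1$. If $a=0$,
then $\Delta=0$. Otherwise $-2a=mb+lb^{-1}$ with $m,l\in\N$ not both zero.

We claim that $a^2\notin\Q_{\le0}$. If $c\notin(-\infty,1]$, we can choose
$\operatorname{Re}b>0$, and then $\operatorname{Re}a<0$. Under the second
assumption, $a^2$ is irrational. So $B=\{b,a\}$ satisfies (H), and it is
not conformal. By Theorem~\ref{thm:main}, it has type $A_1^{(1)}$ or
$A_2^{(2)}$. Thus $a$ is $-\frac12$, $-1$ or $-2$ times $b^{\pm1}$, which
gives the six remaining weights.
\end{proof}
The weight $0$ is the identity field, and at weight $1$ the integrated
field commutes with the whole Virasoro algebra. The other six are the known
integrable perturbations \cite{Zam,KTW}.

\appendix
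\section{The charge of type \texorpdfstring{$I_2(5)$}{I2(5)}}
\label{app:five}
Let $\beta,\gamma$ have equal real length and form the angle $144^\circ$.
Let $X=(e,J)$ and $Y$ be orthonormal components of $J$. Put
$\omega:=\omega_\beta$ and $w:=Y+iX$. Primes denote derivatives. In a
suitable orientation, the reflection that exchanges $\beta$ and $\gamma$ is
\[
 \sigma:\ w\longmapsto e^{i\pi/5}\,\overline w .
\]
It suffices to find $H\in\Wcal_\beta$ with $\sigma H\equiv-H$ modulo total
derivatives. Take
\[
 H=Y^5+10\,\omega Y^3+5\,(\omega_{(-1)}\omega)\,Y
   +p_1\,\omega YY'+p_2\,\omega Y''+p_3\,YY'^2 .
\]
Wick's theorem gives
$\omega_{(-1)}\omega=X^4-2qX^2X'+q^2X'^2-XX''+\frac q3X'''$. After
integration by parts, the components of $H$ by degree are
\begin{align*}
 H_5&=\operatorname{Re}w^5,\\
 H_4&=10q\,(Y^3-X^2Y)X'-p_1X^2YY',\\
 H_3&=p_3\,YY'^2+5(q^2+1)\,YX'^2+(2p_2+5)\,XX'Y'+p_1q\,YX'Y',\\
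 H_2&=q\,(p_2+\tfrac53)\,X'Y''.
\end{align*}
The classes of $H_5$ and $H_2$ are odd under $\sigma$.

The density $H_4$ corresponds to a one-form with exterior derivative
\[
 \Bigl(-10q\,|w|^2+\operatorname{Re}\bigl((ip_1-20q)w^2\bigr)\Bigr)\,
 dX\wedge dY .
\]
Its class is odd when $(ip_1-20q)e^{i\pi/5}$ is real, that is, when
$p_1=20q\tan36^\circ$.

For $H_3$, put $\lambda:=-\frac14p_1q\,(\tan54^\circ+i)$ and
$\mu:=-\frac14p_1q\,(\tan18^\circ+i)$. The numbers $\lambda e^{3i\pi/10}$
and $\mu e^{i\pi/10}$ are purely imaginary. Hence the density
\[
 \operatorname{Re}\bigl(\lambda\,ww'^2+\mu\,\overline w\,w'^2\bigr)
 =\operatorname{Re}(\lambda+\mu)\,Y(Y'^2-X'^2)
  +2\operatorname{Re}(\mu-\lambda)\,XX'Y'+p_1q\,YX'Y'
\]
is odd under $\sigma$. We can choose $p_2$ and $p_3$ so that it equals
$H_3$, provided that
\[
 5(q^2+1)=-\operatorname{Re}(\lambda+\mu)
         =5q^2\,(1+\tan36^\circ\tan18^\circ).
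\]
This condition is
\[
 \boxed{q^2=\cot36^\circ\cot18^\circ=2+\sqrt5=\tau+2+\tau^{-1}.}
\]
It holds exactly when $(\beta,\beta)=\tau^{\pm1}$. Thus the charge exists
at the coupling singled out by Lemma~\ref{lem:pairs}.

\end{document}
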